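\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\mF}{\mathcal F}
\newcommand{\mD}{\mathcal D}
\newcommand{\bW}{\mathbf W}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{{\rm rad}}

\title[The rate of collapse in the fair-competition regime]{The rate of collapse of diffusing and self-attracting particles in the fair-competition regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an aggregation-diffusion equation in $\RR^N$ with porous medium diffusion and the attractive kernel $|x|^k/k$, $-N<k<0$, in the fair-competition regime. We determine for which kernels finite-time blow-up must occur at the rate dictated by scaling. If $k\le 2-N$, and so for every kernel in dimensions one and two, all blow-up is of type~I, and each blow-up point collects strictly more than the critical mass. No symmetry and no restriction on the mass are needed. For every $k>2-N$ the statement is false: we construct type~II singularities by colliding ground states, with an explicit blow-up exponent that can be made arbitrarily large. The proofs rely on functional inequalities between the free energy and its dissipation, and on the fact that degenerate diffusion lets no mass escape from a concentrated core.
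\end{abstract}

\maketitle

\section{Introduction}

Many systems of interacting particles, from chemotactic cells to self-gravitating matter, are described at the macroscopic level by a competition between diffusion and non-local attraction, see \cite{CCH2} and its references. When the two effects are homogeneous of the same degree, the mass decides whether the system can collapse in finite time. This threshold is well understood. Much less is known about the collapse itself, and the first question is how fast it happens.

Let $N\ge1$, $k\in(-N,0)$, $m=1-k/N$ and $W_k(x)=|x|^k/k$. We study the free energy
\begin{equation}
\mF[\rho]=\frac1{m-1}\int\rho^m\,dx+\frac12\iint W_k(x-y)\rho(x)\rho(y)\,dxdy
\end{equation}
and its gradient flow in the Wasserstein metric $\bW$,
\begin{equation}\label{KS}
\partial_t\rho=\Delta\rho^m+\nabla\cdot\big(\rho\,\nabla W_k*\rho\big),\qquad x\in\RR^N .
\end{equation}
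This choice of $m$ is the \emph{fair-competition regime} of Calvez, Carrillo and Hoffmann \cite{CCH1,CCH2}. The mass $M$ replaces the interaction strength of \cite{CCH2}, through $2\chi=M^{2-m}$. There is a critical mass $M_c$, at which $\mF$ has a family of compactly supported minimisers, and above which solutions may blow up. Equation \eqref{KS} is invariant under
\begin{equation}\label{scaling}
\rho\mapsto R^N\rho(R^{2-k}t,Rx).
\end{equation}
Blow-up at time $T$ is said to be of \emph{type I} if $\|\rho(t)\|_\infty\le C(T-t)^{-N/(2-k)}$, and of \emph{type II} otherwise. For the semilinear heat equation, the corresponding question goes back to Giga and Kohn \cite{GK}.

The natural point of comparison is the planar Keller-Segel system, formally $N=2$, $k=0$. There a stationary state of critical mass shrinks at a type II rate \cite{HV,RS}. Radial solutions have recently been classified \cite{BC}, and a collision of two stationary states was constructed in \cite{CGMN}. With non-linear diffusion, the Newtonian case $k=2-N$ has received most attention. The critical mass was found in \cite{BCL}, radial super-critical solutions blow up \cite{BK,Yao}, and an $\eps$-regularity theory is available \cite{Su}. There are radial self-similar solutions which concentrate a continuum of masses \cite{BL,SV}. For other kernels, blow-up has been studied in a one-dimensional particle approximation \cite{CG}, and the formation of a Dirac mass was observed numerically in \cite{CCH2}, where the super-critical dynamics is left open. None of these works bounds the blow-up rate of a general solution of \eqref{KS}.

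We prove that \emph{all blow-up is of type I if and only if $k\le2-N$}, see Theorem~\ref{main}. The mechanism is as follows. A collapse that is faster than scaling has to pass through an almost stationary core, which is close to a minimiser of $\mF$. The size of this core is a neutral mode, and only two effects can reduce it. The first is an excess of mass over $M_c$. Since the diffusion is degenerate, the core can never shed such an excess, and we show that this keeps it from becoming stationary. The second effect is compression by the surrounding matter. It is present exactly when $\Delta W_k>0$ away from the origin, that is, when $k>2-N$. In that range it does produce type II singularities.

Section \ref{prelim} contains the definitions, the main result and a regularity lemma. In Section \ref{ineq} we prove the functional inequalities on which the analysis rests. Section \ref{asym} applies them to the blow-up dynamics, first for $k\le2-N$ and then for $k>2-N$.

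\section{Preliminaries}\label{prelim}

\subsection{Solutions and Ground States: Definition \& Basic Properties}
We write $\lambda=-k\in(0,N)$, so that $m=1+\lambda/N\in(1,2)$, and
\[
K=-W_k,\qquad \Phi=K*\rho,\qquad v=\nabla\Big(\Phi-\frac m{m-1}\rho^{m-1}\Big),\qquad \mD[\rho]=\int\rho|v|^2 .
\]
Then \eqref{KS} reads $\partial_t\rho+\nabla\cdot(\rho v)=0$, and away from the origin
\begin{equation}\label{lap}
\Delta K=(\lambda+2-N)|x|^{-\lambda-2}.
\end{equation}
All densities have mass at most $M$, and constants may depend on $N$, $k$ and $M$.

\begin{definition}\label{def:sol}
A non-negative $\rho\in C([0,T);L^1(\RR^N))$ is a \textbf{solution} on $[0,T)$ if, on $(0,T')\times\RR^N$ for each $T'<T$, we have $\rho\in L^\infty$ and $\nabla\rho^{m/2}\in L^2$, and \eqref{KS} holds in the sense of distributions. It \textbf{blows up} at $T<\infty$ if it is unbounded.
\end{definition}

The gradient condition is the one provided by the entropy estimate. As $m<2$, it implies $\rho\in L^2(0,T';H^1)$. Hence $\nabla\Phi$ and $\mD$ are well defined for all $k$, and the chain rule applies. Our results for $k\le2-N$ are a priori statements about any such solution, and uniqueness is never used. Mass is conserved, and (see \cite[Chapter 8]{AGS} for the second relation)
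\begin{equation}\label{diss}
\frac d{dt}\mF[\rho]=-\mD[\rho],\qquad \bW(\rho(s),\rho(t))^2\le(t-s)\int_s^t\mD .
\end{equation}
Under \eqref{scaling}, $\int\mD\,dt$ is multiplied by $R^\lambda$. For a bounded Lipschitz field $\xi$,
\begin{equation}\label{stress}
\int\rho\, v\cdot\xi=\int\rho^m\,\nabla\cdot\xi-\frac12\iint\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^{\lambda+2}}\rho(x)\rho(y).
\end{equation}
For $\xi=x$, the right-hand side equals $\lambda\mF[\rho]$. The critical mass is defined by the sharp inequality of Hardy-Littlewood-Sobolev type
\begin{equation}\label{HLS}
\frac12\iint|x-y|^{-\lambda}f(x)f(y)\le N\Big(\frac{\|f\|_1}{M_c}\Big)^{2-m}\int f^m .
\end{equation}
Thus $\mF\ge0$ at mass $M_c$. A density of mass $M_c$ with $\mF=0$ is called a \emph{ground state}. We use the following known results.

\begin{proposition}\label{known}
(i) Ground states exist. They are radially non-increasing about a point, compactly supported, Lipschitz and stationary \cite[Theorem 2.8, Corollary 2.5]{CCH1}.

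(ii) Let $k\le2-N$. Every non-zero, compactly supported, Lipschitz, radially non-increasing stationary state is a ground state, and the ground state is unique up to translations and dilations. See \cite[Theorem 3.2]{CCH2} for $N=1$ and \cite[Theorem 2]{CCH3} for $N\ge2$.
\end{proposition}

The theorems quoted in (ii) say that such a state minimises $\mF$ among radially non-increasing densities of the same mass, uniquely up to dilations. Its energy is zero by \eqref{stress}, so its mass is $M_c$.

\subsection{The different cases}
For $J\ge2$ let $s_j=2\sin(\pi j/J)$ and
\begin{equation}\label{gamma}
\omega=\frac{M_c}2\sum_{j=1}^{J-1}s_j^{k},\qquad \tau=\frac{N-2+k}N\,M_c\sum_{j=1}^{J-1}s_j^{k-2},\qquad \gamma_J=\frac\tau\omega .
\end{equation}
If $k>2-N$, then $\gamma_J\ge cJ$, because the first sum is at most $Js_1^k$ and the second is at least $s_1^{k-2}$.

\begin{theorem}[Rate of Collapse]\label{main}
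Let $k\in(-N,0)$ and $m=1-k/N$.

(i) Let $k\le2-N$, and let $\rho$ be any solution that blows up at $T<\infty$. There is $C$, depending on the solution, such that
\[
C^{-1}(T-t)^{-\frac N{2-k}}\le\|\rho(t)\|_\infty\le C(T-t)^{-\frac N{2-k}},\qquad 0\le t<T .
\]
There are finitely many blow-up points. At each of them, the limit measure $\rho(T)$ has a Dirac mass strictly larger than $M_c$.

(ii) Let $k>2-N$, and let $J$ be such that $\gamma_J>1$. There is a solution of mass $JM_c$ which blows up at a finite time $T$, with $\rho(T)=JM_c\,\delta_0$ and
\[
\|\rho(t)\|_\infty=(T-t)^{-\frac{N\gamma_J}{2-k}+o(1)}\qquad\text{as }t\to T .
\]
It consists of $J$ compactly supported pieces, centred at the vertices of a regular polygon of radius $d(t)\sim((2-k)\omega(T-t))^{1/(2-k)}$. After rescaling, each piece converges to a ground state.
\end{theorem}

\subsection{Regularity Tools}
The next lemma covers also the kernels for which $\nabla\Phi$ is a singular integral. For the Newtonian case, compare \cite{Su}. Let $Q_a=B_a\times[-a^{\lambda+2},0]$.

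\begin{lemma}[Small Mass Implies Boundedness]\label{reg}
There are $\eps_*,\beta>0$ with the following property. If $\rho$ is a solution for $-R^{\lambda+2}\le t\le0$ and $Y:=\sup_t\int_{B_R}\rho(t)\le\eps_*$, then
\[
\rho\le CY^\beta R^{-N}\ \text{ on }Q_{R/4},\qquad \iint_{Q_{R/4}}|\nabla(\rho-\kappa)_+|^2\le C(\kappa,R)\quad\text{for all }\kappa>0 .
\]
For $R\le1$, this remains true if a drift bounded by $1$ is added to $v$.
\end{lemma}

\begin{proof}
By scaling we take $R=1$. An additional bounded drift is treated like the far field below.

\emph{Step 1.} Assume first that $\rho\le2\cdot4^N$ on $Q_1$. Fix $\kappa\in(0,1]$. For $a\in[\frac12,1]$ put $\kappa_a=(\frac32-a)\kappa$, $u_a=(\rho-\kappa_a)_+$, and
\[
A_a=|\{\rho>\kappa_a\}\cap Q_a|,\qquad E_a=\sup_{-a^{\lambda+2}\le t\le0}\int_{B_a}u_a^2+\iint_{Q_a}|\nabla u_a|^2<\infty .
\]
Let $a<b$, and let $P$ denote any quantity of the form $C(\kappa(b-a))^{-C}$. We test the equation with $\phi^2u_a$, where $\phi$ is a cut-off between $Q_a$ and $Q_{(a+b)/2}$. This gives
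\[
E_a\le PA_b+P\iint_{\{\rho>\kappa_a\}\cap Q_{(a+b)/2}}|\nabla\Phi|^2 .
\]
If $\rho(x)>\kappa_a$ and $y\in B_b$, then $|\rho(x)-\rho(y)|\le P|u_b(x)-u_b(y)|$. Since $\nabla K$ is odd, for $w\le(b-a)/2$ we have on the domain of integration
\[
|\nabla\Phi(x)|\le P\int_{|z|<w}\frac{|u_b(x)-u_b(x-z)|}{|z|^{\lambda+1}}\,dz+Mw^{-\lambda-1}.
\]
By Minkowski's inequality, $E_a\le Pw^{2(N-\lambda)}E_b+Pw^{-2\lambda-2}A_b$. Taking for $w$ a negative power of $P$, we get $E_a\le\frac12E_b+PA_b$. The usual iteration \cite[Lemma 6.1]{Gi} then yields $E_a\le PA_b$, which contains the gradient bound on $Q_{1/2}$.

The parabolic Sobolev embedding into $L^{2+4/N}$ now gives $A_a\le PA_b^{1+2/N}$. By De Giorgi's iteration \cite[Lemma 7.1]{Gi}, $A_{1/2}=0$ as soon as $A_1\le c\kappa^C$. Since $A_1\le2Y/\kappa$, we obtain $\rho\le CY^\beta\le\frac12$ on $Q_{1/2}$ if $\eps_*$ is small. By continuity in $L^1$, this holds at every time.

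\emph{Step 2.} In general, let $\delta(x,t)=\min\{1-|x|,(1+t)^{1/(\lambda+2)}\}$ and $\Theta=\sup_{Q_1}\delta^N\rho<\infty$. Suppose that $\Theta>2\cdot4^N$. Pick $t_1$ and a Lebesgue point $x_1$ of $\rho(t_1)$ where $\delta^N\rho\ge\Theta/2$. The radius $R_1=\rho(t_1,x_1)^{-1/N}$ is at most $\delta(x_1,t_1)/4$. After rescaling by $R_1$ around $(x_1,t_1)$, the solution is bounded by $2^{N+1}$ on $Q_1$ and equals $1$ at the origin. This contradicts Step 1. Hence $\Theta\le2\cdot4^N$, and Step 1 applies to $Q_{1/2}$ rescaled to unit size.
\end{proof}

\section{Functional inequalities}\label{ineq}

In this section, $\mD[\rho]$ is only evaluated on bounded densities with $\nabla\rho^{m/2}\in L^2$. A solution has this regularity at almost every time.

\subsection{Energy and Dissipation}

\begin{theorem}\label{energy}
For every $k\in(-N,0)$, we have $-\mF[\rho]\le C\,\mD[\rho]^{\lambda/(2\lambda+2)}$.
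\end{theorem}

\begin{proof}
Fix $R>0$ and a small $\eta>0$. Call a ball of radius $R$ heavy if its mass is at least $\eta$. A maximal disjoint family of heavy balls has at most $M/\eta$ members. We triple its balls, and then repeatedly merge those that are close. This gives points $x_j$ and a radius $R'\in[R,C_\eta R]$ such that the balls $B_{2R'}(x_j)$ are disjoint, and every heavy ball lies in some $B_{R'}(x_j)$. Put
\[
\vartheta=\min\Big\{1,\frac1{R'}{\rm dist}\Big(\cdot\,,\bigcup_jB_{R'}(x_j)\Big)\Big\},\qquad \xi=(1-\vartheta^{N+1})(x-x_j)\ \text{ on }B_{2R'}(x_j),
\]
and $\xi=0$ elsewhere. The matrix $I-\nabla\xi$ is symmetric and non-negative, with trace comparable to $\vartheta^N$. On the segment $[x,y]$ we have
\[
\vartheta\le\min\{\vartheta(x),\vartheta(y)\}+\min\{1,|x-y|/R\}.
\]
Since $\lambda<N$, identity \eqref{stress} gives
\[
\lambda\mF-\int\rho\, v\cdot\xi\ge c\int\vartheta^N\rho^m-C\iint\frac{\min\{\vartheta(x),\vartheta(y)\}^N}{|x-y|^\lambda}\rho(x)\rho(y)-CR^{-\lambda}.
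\]
For $a>0$, the function $f=\rho\,1_{\{\vartheta^N>a\}}$ has mass at most $\eta$ in each ball of radius $R$. Averaging \eqref{HLS} over these balls, we find
\[
\iint|x-y|^{-\lambda}f(x)f(y)\le C\eta^{2-m}\int f^m+CR^{-\lambda}.
\]
We integrate over $a\in(0,1)$ and fix $\eta$ small. It follows that $\lambda\mF\ge-CR\sqrt\mD-CR^{-\lambda}$, and we optimise in $R$.
\end{proof}

\subsection{Symmetry and Dissipation}
We now give a static form of the continuous Steiner symmetrisation argument of \cite{CHVY,CHMV}. It has the advantage of passing to singular limits.

Fix a unit vector $e$. On almost every line parallel to $e$, each set $\{\rho>h\}$, $h>0$, is a union of bounded open segments. The layer-cake formula therefore writes
\[
\rho=\int\mathsf u_I\,d\pi(I),
\]
where $\mathsf u_I$ is the uniform probability on the segment $I$, and $\pi$ has the same mass as $\rho$. Let $\gamma_I$ be the $e$-coordinate of the midpoint of $I$. For $\Lambda>0$, define a radial kernel by $K_\Lambda'(r)=-r\max\{r,2\Lambda\}^{-\lambda-2}$, and put
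\[
\mathsf f(I,I')=-\iint\partial_eK_\Lambda(x-y)\,d\mathsf u_I(x)\,d\mathsf u_{I'}(y).
\]
An even function with negative derivative on $(0,\infty)$ keeps this property when averaged over a centred interval. Hence $\mathsf f(I,I')$ has the strict sign of $\gamma_I-\gamma_{I'}$, also when a segment is reduced to a point.

\begin{lemma}\label{steiner}
For every bounded non-decreasing function $g$,
\[
\frac12\iint\big(g(\gamma_I)-g(\gamma_{I'})\big)\mathsf f(I,I')\,d\pi\,d\pi\le\sqrt{\mD[\rho]}\,\Big(\int g(\gamma_I)^2\,d\pi\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Define $\xi$ by $\rho\xi=\int g(\gamma_I)\mathsf u_I\,d\pi$, so that $\int\rho\xi^2\le\int g^2d\pi$. The density takes the same value at both ends of each segment. Hence $\int\rho\xi\,\partial_e\rho^{m-1}=0$, and
\[
-\int\rho\xi\,v\cdot e=-\int\rho\xi\,\partial_e\Phi .
\]
The contribution of $K_\Lambda$ to the last integral is the left-hand side of the lemma. The kernel $K-K_\Lambda$ is radially non-increasing, and so are its radial non-increasing mollifications. By the same formula, their contribution is non-negative. We pass to the limit using $\rho\in H^1$, and conclude by the Cauchy-Schwarz inequality.
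\end{proof}

\begin{corollary}\label{sym}
(i) If $\mD[\rho_n]\to0$ and $\rho_n\to\mu$ vaguely, then $\mu=a\delta_z+f$ for some $z$ and $a\ge0$, with $f$ radially non-increasing about $z$.

(ii) If $\rho$ has mass $M_c$, zero centre of mass and support in $B_\Lambda$, then its spherical average satisfies $\bW(\rho,\rho_\rad)\le C_\Lambda\sqrt{\mD[\rho]}$.
\end{corollary}

\begin{proof}
(i) We parametrise segments by their midpoint and length, and take a vague limit $\pi$ of the measures $\pi_n$. For $\varphi\in C_c$, the map $I\mapsto\int\varphi\,d\mathsf u_I$ is continuous and vanishes at infinity. Thus $\mu=\int\mathsf u_I\,d\pi$. Lemma \ref{steiner} with $g=\arctan$, and lower semi-continuity, show that $\gamma_I$ is $\pi$-a.e.\ constant. So, for each $e$, the measure $\mu$ is symmetric and non-increasing with respect to a hyperplane orthogonal to $e$. If $\mu\ne0$, the group generated by these reflections preserves a finite measure. It then has bounded orbits, hence a fixed point $z$, and (i) follows.

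(ii) Here $\mathsf f(I,I')=(2\Lambda)^{-\lambda-2}(\gamma_I-\gamma_{I'})$ and $\int\gamma_I\,d\pi=0$. The choice $g(\gamma)=\gamma$ on $[-\Lambda,\Lambda]$ gives $\int\gamma_I^2\,d\pi\le C\mD$. Translating each segment by $-2\gamma_Ie$ transports $\rho$ to its reflection, at distance at most $C\sqrt\mD$. Every orthogonal map is a product of at most $N$ reflections, and $\bW^2$ is convex under averaging.
\end{proof}

\subsection{The Case $k>2-N$}
Here $N\ge3$ and $\lambda+2<N$. The transport inequality of \cite{CCH3} is not available in this range. We use instead a convexity property, in the spirit of \cite{DS}. For a radial density $\sigma$ of mass $M_c$ and $\nu\in(0,M_c)$, let $X(\nu)$ be the smallest radius of a centred ball of mass $\nu$.

\begin{proposition}[Hidden Convexity]\label{convex}
Let $k>2-N$. On radial densities of mass $M_c$, both $\mF[\sigma]$ and $\sigma(X(\nu))^{m-1}$, for a.e.\ $\nu$, are convex functions of $Z=X^{-\lambda}$. The ground state is unique up to translations and dilations.
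\end{proposition}

\begin{proof}
With derivatives taken almost everywhere, $1/\sigma(X)=|B_1|(X^N)'$. Therefore
\[
\sigma(X)^{m-1}=C\,|Z'|\,\big(Z/|Z'|\big)^m ,
\]
which is convex in $(Z,|Z'|)$. Its integral in $\nu$ is $\int\sigma^m$.

Let $\mathcal K(a,b)$ be the average of $K(x-y)$ over $|x|=a$, $|y|=b$. By \eqref{lap}, for $|y|=b$,
\[
|\partial B_a|\,\partial_a\mathcal K(a,b)=-(N-2-\lambda)\big(1_{B_a}*|\cdot|^{-\lambda-2}\big)(y),
\]
and this is non-decreasing in $b$. Put $\mathcal G(A,B)=\mathcal K(A^{-1/\lambda},B^{-1/\lambda})$. Then $\partial_A\mathcal G$ is non-decreasing in $B$. It is homogeneous of degree zero, so it is non-increasing in $A$. Hence $\mathcal G(A,B)=B\,\mathcal G(A/B,1)$ is concave, and the interaction energy $-\frac12\iint\mathcal G(Z(\nu),Z(\nu'))$ is convex.

For two centred ground states, equality in the first convexity forces the ratios $Z'/Z$ to agree. Both functions $Z$ are $C^1$ by Proposition \ref{known}(i), so they are proportional.
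\end{proof}

By \eqref{stress}, a density of unit second moment satisfies $\lambda\mF\le\sqrt\mD$. At the critical mass, this can be improved near the ground state.

\begin{theorem}\label{loj}
Let $k>2-N$. Let $\bar\rho$ be the centred ground state with $\int|x|^2\bar\rho=1$, and let $\Lambda$ be such that $\bar\rho\le\Lambda1_{B_\Lambda}$. There is a non-decreasing function $\varpi$, with $\varpi(0^+)=0$, such that
\[
\bW(\sigma,\bar\rho)\le\varpi(\mF[\sigma]),\qquad \mF[\sigma]\le\varpi(\mF[\sigma])\sqrt{\mD[\sigma]}
\]
for all $\sigma\le\Lambda1_{B_\Lambda}$ with mass $M_c$, zero centre of mass and $\int|x|^2\sigma=1$.
\end{theorem}

\begin{proof}
Consider a sequence of such densities with $\mF=\mF[\sigma]\to0$. Any weak limit is a ground state with the same normalisation, so $\varsigma:=\bW(\sigma,\bar\rho)\to0$. It remains to show that $\mF=o(\sqrt\mD)$, and we may assume $0<\mD\to0$.

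\emph{Step 1: two comparisons.} Let $\sigma'\le\Lambda1_{B_\Lambda}$ have mass $M_c$. The geodesic from $\sigma$ to $\sigma'$ is bounded by $\Lambda$, and $\int\rho^m$ is convex along it \cite{McC}. Since $|x|^{-\lambda-2}$ is locally integrable, the second derivative of the interaction energy along the geodesic is bounded in absolute value by $C\bW(\sigma,\sigma')^2$, as in \cite{CLM}. The above-the-tangent inequality \cite[Section 10.4]{AGS} then gives the HWI-type estimate
\begin{equation}\label{HWI}
\mF[\sigma]\le\mF[\sigma']+\sqrt\mD\,\bW(\sigma,\sigma')+C\bW(\sigma,\sigma')^2 .
\end{equation}
Next, expand the interaction energy along the geodesic from $\sigma_\rad$ to $\sigma$. The potential $K*\sigma_\rad$ is $C^{1,1}$. So, up to $O(\bW^2)$, the first order term is $-\int(K*\sigma_\rad)(\sigma-\sigma_\rad)$, which vanishes. Jensen's inequality and Corollary \ref{sym}(ii) give
\begin{equation}\label{radial}
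\mF[\sigma_\rad]\le\mF[\sigma]+C\mD .
\end{equation}

\emph{Step 2: there is no hole at the centre.} Let $\langle\cdot\rangle_a$ denote the average over $B_a$. From $\nabla\sigma^m=\sigma\nabla\Phi-\sigma v$ we get
\[
\Big|\frac d{da}\langle\sigma^m\rangle_a\Big|\le C+C\sqrt\mD\,a^{-N/2}.
\]
For small fixed $a_0$, weak convergence gives $\langle\sigma^m\rangle_{a_0}\ge(\bar\rho(0)/2)^m$. As $N\ge3$, we deduce that $\int_{B_a}\sigma\ge ca^N$ for $a_1\le a\le a_0$, where $a_1=C\mD^{1/(N-2)}$. Let $X$ and $\bar X$ be the radius functions of $\sigma_\rad$ and $\bar\rho$. Then $X\le C\bar X$ for $\nu\ge ca_1^N$, while $X+\bar X\le Ca_1$ for smaller $\nu$.

\emph{Step 3: interpolation.} For $\theta\in(0,\frac12]$, let $\sigma_\theta$ have the radius function
\[
X_\theta=\big((1-\theta)X^{-\lambda}+\theta\bar X^{-\lambda}\big)^{-1/\lambda}.
\]
By Proposition \ref{convex}, $\sigma_\theta\le\Lambda1_{B_\Lambda}$ and $\mF[\sigma_\theta]\le(1-\theta)\mF[\sigma_\rad]$. Wherever $X\le C\bar X$, we have $|X_\theta-X|\le C\theta|X-\bar X|$. Moreover $\|X-\bar X\|_2\le\varsigma$. By Step 2,
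\[
\bW(\sigma_\rad,\sigma_\theta)^2\le C\theta^2\varsigma^2+Ca_1^{N+2}\le C(\theta^2\varsigma^2+\mD).
\]
We apply \eqref{HWI} with $\sigma'=\sigma_\theta$, together with \eqref{radial} and Corollary \ref{sym}(ii). This gives $\theta\mF\le C(\theta^2\varsigma^2+\mD)$. The choice $\theta=\sqrt\mD/(\varsigma+2\sqrt\mD)$ yields $\mF\le C(\varsigma+\sqrt\mD)\sqrt\mD$.
\end{proof}

\section{Blow-up Asymptotics}\label{asym}

For a solution on $[0,T)$ with $T<\infty$, we write
\[
r(t)=(T-t)^{1/(\lambda+2)} .
\]

\subsection{Estimates for All Kernels}
The energy and the displacement of mass always obey the scaling rate. In this subsection and the next, constants in estimates for a given solution may depend on it.

\begin{proposition}\label{general}
Let $k\in(-N,0)$. The limit $\rho(T)=\lim_{t\to T}\rho(t)$ exists as a measure, and
\begin{equation}\label{rate}
\int_0^t\mD\le Cr(t)^{-\lambda},\qquad \bW(\rho(t),\rho(T))\le Cr(t).
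\end{equation}
The blow-up points are the atoms of $\rho(T)$, and each has mass at least $\eps_*$. If $\rho$ blows up, there is such a point, and $\|\rho(t)\|_\infty\ge cr(t)^{-N}$.
\end{proposition}

\begin{proof}
Once $\mF<0$, Theorem \ref{energy} and \eqref{diss} give $\frac d{dt}|\mF|^{-(\lambda+2)/\lambda}\le-c$ up to time $T$. Hence $\mF[\rho(t)]\ge-Cr(t)^{-\lambda}$, which is the first bound. The second follows by summing \eqref{diss} over dyadic time intervals.

Near a point where $\rho(T)$ has mass less than $\eps_*$, and also near infinity, Lemma \ref{reg} applies uniformly as $t\to T$. If $x_0$ is an atom, then by \eqref{rate} the ball $B_{Cr(t)}(x_0)$ has mass at least $\eps_*/2$ at time $t$. This gives the lower bound.
\end{proof}

\subsection{Type I Asymptotics: $k\le2-N$}
We need two preliminary results. The first describes the solution at scales much smaller than $r(t)$, where by \eqref{rate} the rescaled dissipation is small.

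\begin{lemma}[Almost Stationary Solutions]\label{structure}
Let $k\le2-N$, and let $\rho_n$ be solutions on $[0,t_0]$ with $\int_0^{t_0}\mD[\rho_n]\to0$. A subsequence converges vaguely, uniformly in time, to a time-independent measure $\mu$. This limit is zero, a Dirac mass of size at least $\eps_*$, or a ground state.
\end{lemma}

\begin{proof}
Convergence follows from \eqref{diss}. By Corollary \ref{sym}(i), after a translation, $\mu=a\delta_0+f$ with $f$ radially non-increasing. Lemma \ref{reg} applies near every point where $\mu$ has mass less than $\eps_*$. In particular, $a=0$ or $a\ge\eps_*$.

We can choose $t_n\in[t_0/2,t_0]$ such that $\mD[\rho_n(t_n)]\to0$ and, away from the atom, each $(\rho_n(t_n)-\kappa)_+$, $\kappa>0$, is bounded in $H^1_{loc}$. Away from the atom, $\rho_n(t_n)$ is then locally bounded and converges strongly to $f$. Also $(f-\kappa)_+\in H^1_{loc}$ there, and we may pass to the limit in \eqref{stress}.

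Suppose that $f\neq0$, and let $R_f$ be the radius of its support. We obtain
\[
\frac m{m-1}f^{m-1}=K*\mu+{\rm const}\qquad\text{on }\{0<|x|<R_f\}.
\]
If $a>0$, then $f\ge c|x|^{-N}$ near the origin, which is not integrable. If $R_f=\infty$, the constant is zero and the same happens at infinity. So $\mu=f$ is bounded and compactly supported. It has no jump at $R_f$, and therefore $\frac m{m-1}f^{m-1}=(K*f+{\rm const})_+$ everywhere. Convolution with $K$ gains $N-\lambda$ derivatives and $1/(m-1)>1$, so $f$ is Lipschitz. Proposition \ref{known}(ii) concludes the proof.
\end{proof}

The second result is where the degeneracy of the diffusion enters. It is essential that its conclusion has no error term, because it will be iterated an unbounded number of times.

\begin{lemma}[No Mass Escapes]\label{trap}
There are $t_*,\eta>0$ with the following property. If $\rho$ is a solution on $[0,t_*]$ and, at all these times,
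\begin{equation}\label{hyp}
\int_{B_1}\rho\ge\frac{M_c}2,\qquad \int_{B_{1/\eta}\setminus B_1}\rho\le\eta,
\end{equation}
then $\int_{B_2}\rho(t_*)\ge\int_{B_4}\rho(0)$.
\end{lemma}

\begin{proof}
On $\{\frac32\le|x|\le\frac92\}$, the mass in $B_1$ creates a drift whose radial component is at most $-3g$, for some constant $g>0$. Put $t_*=5/(2g)$, $a(t)=\frac{17}4-gt$, $w_j=\frac18(1+2^{-j})$, and
\[
\Sigma_j(t)=\big\{\big||x|-a(t)\big|<w_j\big\},\qquad Y_j=\sup_t\int_{\Sigma_j}\rho\le\eta,\qquad I_j=\int_0^{t_*}\!\!\int_{\Sigma_j}\rho^m .
\]
We apply Lemma \ref{reg} at points of $\Sigma_{j+1}(t)$, with radius $R=\min\{c2^{-j},t^{1/(\lambda+2)}\}$. It gives $\rho^{m-1}\le CY_j^{\beta'}R^{-\lambda}$, where $\beta'=\beta(m-1)$. As $t^{-\lambda/(\lambda+2)}$ is integrable,
\begin{equation}\label{super}
I_{j+1}\le C2^{\lambda j}Y_j^{1+\beta'} .
\end{equation}

Let $j\ge2$. Let $\phi_j$ be a non-increasing function of $|x|-a(t)$ which goes from $1$ to $0$ across $\Sigma_j$. We choose it with $|\nabla\phi_j|\le C$, $|D^2\phi_j|\le C2^j$, and $|\nabla\phi_j|\ge c$ on $\Sigma_{j+1}$. Note that $\partial_t\phi_j=-g|\nabla\phi_j|$. In $\frac d{dt}\int\phi_j\rho$, we split the attraction according to the position of the source.
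\begin{itemize}
\item The mass in $B_1$ contributes at least $3g\int|\nabla\phi_j|\rho$.
\item The mass in $\Sigma_{j-1}$ contributes at most $C2^j\int_{\Sigma_{j-1}}\rho^m$ in absolute value, by symmetrisation as in \eqref{stress} and by \eqref{HLS}. The diffusion term has the same bound.
\item For $i\le j-2$, the set $\Sigma_i\setminus\Sigma_{i+1}$ is at distance at least $c2^{-i}$ from $\Sigma_j$. By \eqref{hyp}, the drift on $\Sigma_j$ from all the remaining mass is thus at most
\[
f_j=C\eta+C\sum_{i\le j-2}2^{(\lambda+1)i}Y_i .
\]
\end{itemize}
Suppose that $\delta:=\int_{B_4}\rho(0)-\int_{B_2}\rho(t_*)>0$. We have $\phi_j(0)\ge1_{B_4}$ and $\phi_j(t_*)\le1_{B_2}$. So, provided that $f_j\le g$, integration in time gives
\begin{equation}\label{gain}
\delta+c\int_0^{t_*}\!\!\int_{\Sigma_{j+1}}\rho\le C2^jI_{j-1}.
\end{equation}

Now let $\phi$ be a cut-off between $\Sigma_{j+2}$ and $\Sigma_{j+1}$. We symmetrise the interactions within $\Sigma_j$, and bound the drift from outside $\Sigma_j$ by $C2^{(\lambda+1)j}$. This gives
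\[
\Big|\frac d{dt}\int\phi\rho\Big|\le C^j\Big(\int_{\Sigma_{j+1}}\rho+\int_{\Sigma_j}\rho^m\Big).
\]
The supremum of a function of time is bounded by its mean plus its variation. With \eqref{super} and \eqref{gain}, we obtain
\[
\delta+Y_{j+2}\le C^jY_{j-2}^{1+\beta'}\qquad\text{if }f_j\le g .
\]
Choose $b\ge2^{\lambda+2}$ with $b^{\beta'}\ge C$, and then $\eta$ small. Induction shows that $Y_j\le\eta b^{4-j}$, $f_j\le g$ and $\delta\le\eta b^{2-j}$ for all $j\ge2$. This contradicts $\delta>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
The lower bound and the finiteness of the blow-up set are in Proposition \ref{general}. In this proof, $\bar\rho$ is the ground state with support $\overline B_{1/8}$. Let $\psi$ be smooth and radially non-decreasing, equal to $|y|^2/2$ on $B_1$ and constant outside $B_2$. Put $\Psi=\psi(\infty)-\psi$.

\smallskip
\emph{Step 1: cores.} For $z\in\RR^N$ and $\ell>0$, let $\tilde\rho(y)=\ell^N\rho(t,z+\ell y)$. Consider the conditions
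\begin{equation}\label{orth}
\int\nabla\psi\,\tilde\rho=0,\qquad \int\Psi\tilde\rho=\int\Psi\bar\rho .
\end{equation}
At $\tilde\rho=\bar\rho$, their Jacobian in $(z,\ell)$ is diagonal and invertible. Fix a small closed vague neighbourhood $\mathcal N$ of $\bar\rho$ with the following properties. The Jacobian is uniformly invertible on $\mathcal N$, and all its elements have mass at least $M_c/2$ in $B_1$. It contains no Dirac mass, and $\bar\rho$ is the only ground state in it that satisfies \eqref{orth}. We call $(z,\ell)$ a \emph{core} at time $t$ if $\tilde\rho\in\mathcal N$ and \eqref{orth} holds. By \eqref{rate} and Lemma \ref{structure},
\begin{equation}\label{close}
\tilde\rho\to\bar\rho\quad\text{along any sequence of cores with }\ell/r(t)\to0 .
\end{equation}
So there is a small $\zeta>0$ such that any core with $\ell\le2\zeta r$ lies in the interior of $\mathcal N$. By the implicit function theorem, it can be followed in both directions of time as long as $\ell\le2\zeta r$, and
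\begin{equation}\label{speed}
|\dot z|+|\dot\ell|\le C\sqrt\mD .
\end{equation}
We shall decrease $\zeta$ a finite number of times. Since $\rho$ is bounded on $[0,T/2]$, we may assume that cores with $\ell\le\zeta r$ only occur for $t>T/2$. By \eqref{close}, \eqref{diss} and Lemma \ref{reg}, they satisfy $\tilde\rho\le C$ on $B_4$.

Let $R(t)$ be the largest radius for which all open balls have mass at most $\eps_*/2$ at time $t$. If $R(t)\ge cr(t)$ for all $t$, then Lemma \ref{reg} gives the type I bound. Otherwise $R(t_n)/r(t_n)\to0$ along a sequence. We rescale by $R(t_n)$ around a ball of radius $2R(t_n)$ with mass larger than $\eps_*/2$. The limit in Lemma \ref{structure} is non-zero and has no atom larger than $\eps_*/2$, so it is a ground state. Thus, \emph{if the type I bound fails, there are cores with $\ell/r$ arbitrarily small}. We show that this is impossible.

\smallskip
\emph{Step 2: the neighbourhood of a core.} There is $\delta>0$, independent of $\zeta$, with $t_*\delta^{\lambda+2}\le\frac14$ and the following property. If $(z,\ell)$ is a core at time $t$ and $\ell/4\le R\le\delta r(t)$, then \eqref{hyp} holds for the solution rescaled by $R$ around $(z,t)$.

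To see this, consider a sequence with $R/r\to0$. By \eqref{close} and Lemma \ref{structure}, the rescaled solutions have a limit along a subsequence. It is a ground state supported in $\overline B_{1/2}$ if $R/\ell$ stays bounded, and a Dirac mass of size at least $M_c$ at the origin otherwise. In both cases \eqref{hyp} eventually holds.

With $t_R=t+t_*R^{\lambda+2}$, Lemma \ref{trap} therefore gives
\begin{equation}\label{in}
\int_{B_{2R}(z)}\rho(t_R)\ge\int_{B_{4R}(z)}\rho(t).
\end{equation}
The left-hand side is at most $\int_{B_{3R}(z)}\rho(t)+R^{-2}\bW(\rho(t),\rho(t_R))^2$. By \eqref{diss},
\[
\int_{B_{4R}(z)\setminus B_{3R}(z)}\rho(t)\le t_*R^\lambda\int_t^{t_R}\mD .
\]
Suppose that the core is followed on a time interval $I\subset[t_1,(t_1+T)/2]$, and let $\theta\le\delta$. We multiply by $R^{-\lambda-3}$, and integrate over $R\in[\ell/4,\theta r]$ and $t\in I$. By Fubini's theorem and \eqref{rate},
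\begin{equation}\label{neck}
\int_I\int_{\ell\le|x-z|\le3\theta r}\frac{\rho}{|x-z|^{\lambda+2}}\,dxdt\le C\int_0^{\theta r(t_1)}R^{\lambda-1}dR\ \cdot r(t_1)^{-\lambda}\le C\theta^\lambda .
\end{equation}
Taking $\theta=\delta$, we see that the integral over the whole region $|x-z|\ge\ell$ is bounded independently of $\zeta$.

\smallskip
\emph{Step 3: the size of a core.} Let $\mathfrak m(t)=\int_{B_1}\tilde\rho$. Differentiating \eqref{orth}, we get
\[
\frac{\dot\ell}\ell\int y\cdot\nabla\psi\,\tilde\rho=\ell^{-\lambda-2}\int\tilde\rho\,\tilde v\cdot\nabla\psi ,
\]
where $\tilde v$ is the velocity field of $\tilde\rho$. The integral on the left is close to $\int|y|^2\bar\rho>0$. We evaluate the integral on the right by \eqref{stress}, splitting $\tilde\rho$ over $B_1$, $B_4\setminus B_1$ and the exterior of $B_4$.

The terms involving only $B_1$ sum to $\lambda\mF[\tilde\rho1_{B_1}]$, which is at least $-C(\mathfrak m-M_c)_+$ by \eqref{HLS}. The other terms within $B_4$ are $O(\int_{B_4\setminus B_1}\tilde\rho)$, since $\tilde\rho\le C$ there. What remains is $\int_{|x|\ge4}\Gamma\tilde\rho$, where, by \eqref{orth},
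\[
\Gamma(x)=\int\tilde\rho(y)\,\nabla\psi(y)\cdot\big(\nabla K(y-x)-\nabla K(-x)\big)\,dy .
\]
After multiplication by $|x|^{\lambda+2}$, the test functions in this formula are bounded in $C^1$ and supported in $\overline B_2$. By \eqref{close}, we may replace $\tilde\rho$ by $\bar\rho$ up to an error $o(1)|x|^{-\lambda-2}$, where $o(1)\to0$ as $\zeta\to0$. Now $y\bar\rho=-\nabla G$ for a function $G\ge0$ supported in $\overline B_{1/8}$. So the main term is
\[
\int G(y)\,\Delta K(y-x)\,dy\ge0 .
\]
Here we used \eqref{lap} and $k\le2-N$. We now integrate in time over $I=[t_1,t_2]$, using \eqref{neck} with $\theta=2\zeta$ and with $\theta=\delta$. If $\ell\le\zeta r$ on $I$ and $t_2\le(t_1+T)/2$, we obtain
\begin{equation}\label{size}
\log\frac{\ell(t_2)}{\ell(t_1)}\ge-o(1)-C\int_{t_1}^{t_2}\ell^{-\lambda-2}(\mathfrak m-M_c)_+\,dt .
\end{equation}
We fix $\zeta$ so that this $o(1)$ is at most $\log2/(2\lambda+4)$.

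\smallskip
\emph{Step 4: a small core has an excess of mass.} Take a core with $\ell<\zeta r/2$ at some time $t_3$. Follow it backwards until the first time $t_1>T/2$ at which $\ell=\zeta r$. Let $t_2$ be the smaller of $(t_1+T)/2$ and the first time after $t_1$ at which $\ell=\zeta r/2$. In both cases
\[
\ell(t_2)\le2^{-1/(\lambda+2)}\ell(t_1),\qquad \int_{t_1}^{t_2}\ell^{-\lambda-2}\,dt\le C\zeta^{-\lambda-2}.
\]
By \eqref{size}, there is a time in $[t_1,t_2]$ at which
\begin{equation}\label{excess}
\mathfrak m\ge M_c+c\zeta^{\lambda+2}.
\end{equation}

This excess is kept. Indeed, let $t^+=t+t_*(\ell(t)/4)^{\lambda+2}$. By \eqref{speed} and \eqref{rate}, $z$ and $\ell$ vary on $[t,t^+]\cap[t_1,t_3]$ by at most $C\zeta^{\lambda/2}\ell(t)$, which we may assume to be less than $\ell(t)/10$. If $t^+\le t_3$, then \eqref{in} with $R=\ell(t)/4$ gives $\mathfrak m(t^+)\ge\mathfrak m(t)$. After finitely many steps, we reach a time $t'\le t_3$ at which \eqref{excess} holds and $\ell(t')/r(t')\le2\ell(t_3)/r(t_3)$.

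If the last ratio could be arbitrarily small, \eqref{close} would give $\mathfrak m(t')\to M_c$. This contradicts \eqref{excess}, since $\zeta$ is fixed. The type I bound is proved.

\smallskip
\emph{Step 5: the collapsed mass.} Suppose that $\rho(T)$ has an atom of mass $a\le M_c$ at the origin. Fix $L$ large, put $r_0=r(t_0)$ and $R=Lr_0$, and let $t_0\to T$. By \eqref{rate}, for all $t\in[t_0,T)$,
\[
\int_{B_{4R}}\rho(t)\le a+o(1),\qquad \int_{B_R}\rho(t)\ge a-CL^{-2}.
\]
The type I bound gives $\rho^{m-1}+\Phi\le Cr(t)^{-\lambda}$. Let $\Psi_R=R^2\Psi(\cdot/R)$. Splitting \eqref{stress} as in Step 3, we find
\[
\frac d{dt}\int\Psi_R\rho\le\big(o(1)+CL^{-2}\big)r(t)^{-\lambda}+CR^{-\lambda}.
\]
So $\int\Psi_R\rho$ increases by at most $(o(1)+CL^{-2}+CL^{-\lambda})r_0^2$ between $t_0$ and $T$. On the other hand, $\int\Psi_R\rho(T)\ge a\Psi_R(0)$, while
\[
\int\Psi_R\rho(t_0)\le(a+o(1))\Psi_R(0)-\frac12\int_{B_R}|x|^2\rho(t_0).
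\]
Since $\rho(t_0)\le Cr_0^{-N}$, the last integral is at least $cr_0^2$, with $c$ independent of $L$. For $L$ large, this is a contradiction.
\end{proof}

\subsection{Type II Asymptotics: $k>2-N$}
In this range $\|D^2\Phi\|_\infty\le C(M+\|\rho\|_\infty)$, so \eqref{KS} is a porous medium equation with a Lipschitz drift. We use the classical theory for this situation, see \cite{BH,BRB,KY}. A bounded, compactly supported datum gives rise to a solution with the same symmetries, which continues as long as it stays bounded. For a given drift, the comparison principle holds. In particular, neither $\|\rho(t)\|_\infty$ nor the support can increase by a jump.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\bar\rho$ be as in Theorem \ref{loj}, with support $\overline B_{\bar R}$. Let $e_0,\dots,e_{J-1}$ be the vertices of the unit regular polygon in the $(x_1,x_2)$-plane, with $e_0$ on the $x_1$-axis. For small $\ell_0$, take
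\[
\rho(0,x)=\sum_{j=0}^{J-1}\ell_0^{-N}\bar\rho\big((x-e_j)/\ell_0\big).
\]
The solution is invariant under the rotation by $2\pi/J$ and under $x_i\mapsto-x_i$ for $i\ge2$. As long as it consists of $J$ separate pieces, the piece $\rho^0$ issued from $e_0$ has mass $M_c$ and centre of mass $z=d(t)e_0$. Define
\[
\ell^2=\int|x-z|^2\rho^0,\qquad \sigma(s,y)=\ell^N\rho^0(t,z+\ell y),\qquad ds=\ell^{-\lambda-2}dt,\qquad \epsilon=(\ell/d)^{\lambda+2}.
\]
Write $E=\mF[\sigma]\ge0$, $\mD=\mD[\sigma]$ and $b=\ell_s/\ell$. With $v$ the velocity field of $\sigma$ itself,
\begin{equation}\label{sigma}
\partial_s\sigma+\nabla\cdot\big(\sigma(v+f-by)\big)=0,\qquad f(y)=\ell^{\lambda+1}\big(\nabla K*(\rho-\rho^0)(z+\ell y)-\dot z\big).
\end{equation}
Fix $\theta\in(0,1]$ with $\lambda\theta\le(\tau-\omega)/2$, and a large $\Lambda$ to be chosen below. We work on the maximal interval on which
\begin{equation}\label{boot}
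\sigma\le2\Lambda,\qquad {\rm supp}\,\sigma\subset\overline B_{\bar R+2},\qquad E\le\theta\epsilon,\qquad \ell/d\le2\ell_0 .
\end{equation}
These bounds are strict at $s=0$, and we show that they all improve. Below, $o(1)$ tends to zero with $\epsilon$. Theorem \ref{loj} applies and gives $\bW(\sigma,\bar\rho)=o(1)$.

\smallskip
\emph{Step 1: the parameters.} The velocity $\dot z$ is the mean over $\rho^0$ of the drift created by the other pieces. Since $|e_0-e_j|=s_j$ and $(e_0-e_j)\cdot e_0=s_j^2/2$,
\begin{equation}\label{d}
d_s/d=-(\omega+o(1))\epsilon .
\end{equation}
Both $f$ and $y$ have zero mean with respect to $\sigma$. Hence, in $C^1(B_{\bar R+3})$,
\[
f=\epsilon\,(Hy+o(1)),\qquad H=M_c\sum_{j=1}^{J-1}D^2K(e_0-e_j).
\]
By \eqref{lap} and \eqref{gamma}, ${\rm tr}\,H=-N\tau$. We differentiate the constraint $\int|y|^2\sigma=1$, and use that $\bar\rho$ is radial. This gives
\begin{equation}\label{b}
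b=\lambda E+\int\sigma\,y\cdot f=\lambda E-(\tau+o(1))\epsilon .
\end{equation}
As $\epsilon_s=(\lambda+2)(b-d_s/d)\epsilon$, our choice of $\theta$ yields
\begin{equation}\label{eps}
-C\epsilon^2\le\epsilon_s\le-c\epsilon^2 .
\end{equation}
So $\ell/d$ decreases, which improves the last bound in \eqref{boot}.

\smallskip
\emph{Step 2: the energy.} By \eqref{sigma},
\[
E_s=-\mD-\int\sigma\,v\cdot f+\lambda bE\le-\frac12\mD+C\epsilon^2 .
\]
By Theorem \ref{loj} and \eqref{eps}, the ratio $q=E/\epsilon$ satisfies
\begin{equation}\label{q}
q_s\le\epsilon\Big(C-\frac{q^2}{2\varpi(\epsilon)^2}\Big).
\end{equation}
Since $q(0)=0$, we get $q\le C\varpi(\epsilon(0))$. This is less than $\theta/2$ if $\ell_0$ is small.

\smallskip
\emph{Step 3: the height and the support.} We extend $\sigma$ by $\bar\rho$, and $f-by$ by zero, for $s<0$. Lemma \ref{reg} applies to \eqref{sigma}, since the additional drift is $o(1)$ on the support. Choose $R_0\le1$ such that all balls of radius $R_0$ have $\bar\rho$-mass at most $\eps_*/4$. For small $\ell_0$, their $\sigma$-mass is at most $\eps_*$. Hence $\sigma\le CR_0^{-N}$, with $C$ independent of $\Lambda$. We choose $\Lambda$ larger than this bound and than $\bar R+2$, which improves the first bound in \eqref{boot}. The same lemma gives $\sigma=o(1)$ near the sphere $|y|=\bar R+1$.

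Let $\mathsf b=\nabla K*\sigma+f-by$ be the total drift. On $\{\bar R+1\le|y|\le\bar R+2\}$ we have $\mathsf b\cdot y/|y|\le-g$ and $|\nabla\cdot\mathsf b|\le C$, for a constant $g>0$. Consider the pressure
\[
p=\frac g2\big(\bar R+1+\delta-|y|\big)_+ .
\]
Where $p>0$ and $|y|\ge\bar R+1$,
\[
|\nabla p|^2-\mathsf b\cdot\nabla p+(m-1)p\,(\Delta p-\nabla\cdot\mathsf b)\le-\frac{g^2}4+Cg\delta\le0,
\]
if $\delta\le\frac12$ is small. So the density $(\frac{m-1}mp)^{1/(m-1)}$ is a supersolution outside $B_{\bar R+1}$. It dominates $\sigma$ there initially and, for small $\ell_0$, on the boundary sphere. By comparison, ${\rm supp}\,\sigma\subset\overline B_{\bar R+3/2}$.

\smallskip
\emph{Step 4: conclusion.} On bounded intervals of $s$, the scale $\ell$ is bounded below, so $\rho$ stays bounded. Hence \eqref{boot} holds for all $s\ge0$. By \eqref{eps}, $\epsilon\to0$ and $\int_0^\infty\epsilon\,ds=\infty$. Thus $\sigma\to\bar\rho$, and $q\to0$ by \eqref{q}. From \eqref{d} and \eqref{b},
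\[
d\to0,\qquad \frac{d}{dt}\,d^{\lambda+2}\to-(\lambda+2)\omega,\qquad \frac{\log\ell}{\log d}\to\frac\tau\omega=\gamma_J .
\]
So $s=\infty$ corresponds to a finite time $T$, and $d^{\lambda+2}\sim(\lambda+2)\omega(T-t)$. Finally, \eqref{boot} shows that $\|\rho(t)\|_\infty$ is comparable to $\ell^{-N}$.
\end{proof}

\begin{remark}[Scope of the Results]
The solutions in Theorem \ref{main}(ii) have pieces of exactly critical mass, and we do not claim that they are stable. By \eqref{rate}, their dissipation and their transport distance to $\rho(T)$ still obey the scaling bounds. In case (i), we have determined the rate and the concentration of mass. We have not proved that the rescaled solution converges to a self-similar profile.
\end{remark}

\end{document}
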